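# Optimal regularity of calibrations in codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Federer proved in 1974 that homologically area-minimizing hypersurfaces are calibrated by bounded measurable forms. We prove that on a closed oriented Riemannian manifold of dimension $n\le7$ they are calibrated by smooth forms. We also prove that every class in $H^{n-1}$ of comass one contains a canonical Lipschitz calibration. In higher dimensions the canonical calibration lies in $W^{1,p}$ for all $p<8$. It is locally Lipschitz off a closed set of codimension at least $8$, on which every calibration in the class is discontinuous. These bounds are sharp. As applications, we prove Backus's conjecture on canonical laminations in high dimensions, characterize the directions of differentiability of the stable norm, and obtain a sharp quantitative convexity inequality for it.

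## 1. Introduction

Let $(M,g)$ be a smooth closed connected oriented Riemannian manifold of dimension $n\ge2$. We identify a vector field $X$ with the $(n-1)$-form $\iota_X\mathrm{vol}$. Closed forms then correspond to divergence-free fields, and comass to length. By Poincaré duality we identify $H_{n-1}(M;\mathbb R)=H^1(M;\mathbb R)$ and $H^{n-1}(M;\mathbb R)=H_1(M;\mathbb R)$, with pairing $\langle[X],[\eta]\rangle=\int_M\eta(X)$.

The *stable norm* $\|a\|=\inf_{\eta\in a}\int_M|\eta|$ is the least mass of a real cycle in $a$. Let $\|\cdot\|_*$ be the dual norm and $B^*$ its closed unit ball. The *calibrations* in a class $\rho\in B^*$ are the elements of
$$\mathcal C_\rho=\{Y\in L^\infty:\ \operatorname{div}Y=0,\ |Y|\le1,\ [Y]=\rho\}.$$

### Previous results

Federer [Fe] proved that $\mathcal C_\rho\neq\emptyset$, and that every homologically minimizing integral $(n-1)$-cycle is calibrated by such a measurable field. For $n=2$, weak KAM theory gives continuous calibrations (Fathi–Siconolfi [FS]) and even Lipschitz ones (Bernard [Be]). For $n\ge3$, I know of no general improvement on $L^\infty$.

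Auer and Bangert [AB2, Theorem 4.2] showed that a calibration is discontinuous at the singular points of any hypersurface it calibrates. So continuous calibrations need not exist for $n\geq 8$. Freedman asked for the best regularity of a calibration of a smooth minimizing hypersurface, and Liu [Li] showed that for $n\ge8$ continuity can fail even then. Zhang [Zh, Question B] asked for a criterion for the existence of a smooth calibration in a fixed metric.

For $3\le n\le7$, the existence of continuous calibrations is recorded as open in [Ba1, §3.3], and is considered unlikely in general in [Ba2]. Continuity is assumed in [BC] and [FH]. Working with measurable calibrations, Backus [Ba1] proved for $n\le7$ that the hypersurfaces calibrated by all of $\mathcal C_\rho$ form a lamination. He conjectured that for $n\ge8$ this holds off a closed set of dimension at most $n-3$.

### New results

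For a set $E$ of locally finite perimeter in an open subset of $M$, write $\partial E$ for the support of $D1_E$ and $\nu$ for the inner unit normal. We say that $Y$ *calibrates* $E$ if $\operatorname{div}(1_EY)=|D1_E|$. If every $Y\in\mathcal C_\rho$ calibrates $E$, we call $\partial E$ a *$\rho$-sheet*. Let $\Lambda_\rho$ be the union of all $\rho$-sheets, and $Z_\rho$ the union of their singular sets. Put
$$\theta_Y=\sqrt{1-|Y|^2},\qquad \hat Y=(Y,-\theta_Y),\qquad \mathcal A(Y)=\int_M\theta_Y .$$

**Theorem A.** *For every $\rho\in B^*$, the functional $\mathcal A$ has a unique maximizer $X_\rho$ on $\mathcal C_\rho$. It has the following properties.*

1. *If $n\le7$, then $\|\nabla\hat X_\rho\|_{L^\infty}\le C(M,g)$. In every dimension, $\|\nabla\hat X_\rho\|_{L^p}\le C(M,g,p)$ for $1\le p<8$.*
2. *The set $Z_\rho$ is closed. It is empty if $n\le7$, and otherwise has upper Minkowski dimension at most $n-8$. The field $\hat X_\rho$ is locally Lipschitz on $M\setminus Z_\rho$. Every $Y\in\mathcal C_\rho$ is discontinuous at every point of $Z_\rho$.*
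3. *The set $\Lambda_\rho$ is closed, and is nonempty exactly when $\|\rho\|_*=1$. Off $\Lambda_\rho$, the field $X_\rho$ is smooth and $|X_\rho|<1$. The $\rho$-sheets form a Lipschitz lamination in $M\setminus Z_\rho$ with unit normal $X_\rho$.*

Thus singular sheets are the only obstruction to a continuous calibration, and a class with a continuous calibration has a Lipschitz one. For $n\le7$, Backus's lamination is exactly $\{|X_\rho|=1\}$. For $n\ge8$, Theorem A proves the last conjecture of [Ba1, §6.2], with the optimal $n-8$ in place of $n-3$.

A given class $\rho$ may contain no $C^1$ calibration (§8). For integral homology classes, a suitable choice of $\rho$ does much better.

**Theorem B.** *Let $0\ne a\in H_{n-1}(M;\mathbb Z)$. The following are equivalent.*

1. *Every mass-minimizing integral cycle in $a$ has smooth support.*
2. *There is a continuous calibration $X$ with $\langle[X],a\rangle=\|a\|$.*
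3. *There is a $C^\infty$ calibration $X$ with $\langle[X],a\rangle=\|a\|$, such that $\{|X|=1\}$ is the union of the supports of those cycles.*

*In particular, for $n\le7$, a closed oriented hypersurface minimizes area in its homology class if and only if a smooth closed form calibrates it.*

The next two results are applications of Theorem A.

**Theorem C.** *In every dimension, the smallest face of $B^*$ containing $\rho$ has as its direction space the image of*
$$H_1(M\setminus\Lambda_\rho;\mathbb R)\longrightarrow H_1(M;\mathbb R).$$
*In particular, every face of $B^*$ has a rational direction space. If $a\ne0$ and $\rho$ is in the relative interior of the subdifferential of $\|\cdot\|$ at $a$, then $t\mapsto\|a+tb\|$ is differentiable at $0$ if and only if $b$ vanishes in $H^1(M\setminus\Lambda_\rho;\mathbb R)$.*

So the directions of differentiability at $a$ form a rational subspace containing $a$. This contains the theorem of Auer and Bangert [AB2] that the stable norm is differentiable at $a$ along the smallest such subspace. For earlier descriptions on surfaces and on tori, see [Ma] and [CGN].

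**Theorem D.** *Let $n\le7$ and fix a norm $|\cdot|$ on $H^2(M;\mathbb R)$. There is $C$ such that, whenever $\|a\|=\|b\|=1$ and $a\smile b\ne0$,*
$$2-\|a+b\|\ \ge\ \exp\big(-C/|a\smile b|\big).$$

The qualitative inequality $\|a+b\|<2$ was announced in [AB1] and proved in [Ba1]. The exponential rate is sharp (§8).

### Method

When $\|\rho\|_*<1$, the field $\hat X_\rho$ is the unit normal of a foliation of $M\times\mathbb R$ by minimal graphs. We estimate this foliation uniformly in $\rho$. As $\|\rho\|_*\to1$, some leaves become vertical, and these turn out to be exactly the $\rho$-sheets.

The duality between $\mathcal A$ and the area of graphs is classical [ET]. The use of Harnack's inequality for minimal foliations goes back to Solomon [So], and curvature estimates for minimal graphs with $n\le7$ to Simon [Si3]. In higher dimensions we combine the covering argument of Cheeger and Naber [CN] with cone splitting for disjoint minimizers, as used by Chodosh, Mantoulidis and Schulze [CMS].

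## 2. Preliminaries

If $\operatorname{div}Y=0$, $|Y|\le1$ and $u\in BV_{\rm loc}$, then smoothing $u$ shows that $\operatorname{div}(uY)$ is a measure with $|\operatorname{div}(uY)|\le|Du|$. Hence a calibrated set is *minimizing*: it minimizes perimeter under compactly supported changes.

We use the following standard facts. In (F1)–(F3) the ambient manifold has dimension $m$. See [Gi, Si1] for the first two.

**(F1)** A sequence of minimizing sets, for smoothly converging metrics, subconverges in $L^1_{\rm loc}$ to a minimizing set. The perimeter measures converge, and the boundaries converge locally in the Hausdorff sense. Near regular points of the limit, the convergence is smooth with multiplicity one. Area ratios at boundary points are bounded above and below and satisfy the monotonicity formula. In $\mathbb R^m$, constant area ratio characterizes cones. A point with a half-space as a tangent cone is regular.

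**(F2)** The singular set has Hausdorff dimension at most $m-8$. If a minimizing cone in $\mathbb R^m$ is not a half-space and is invariant under translation by a linear subspace $V$, then $\dim V\le m-8$. Our cones always have nonempty boundary.

**(F3)** (Strict maximum principle [Si2, Il].) Nested minimizing sets whose boundaries share a point coincide near that point. Each point of a minimizing boundary has a neighborhood meeting only one component of its regular part.

**(F4)** (Interior gradient estimate [Sp].) A solution $u$ of the minimal surface equation on a small ball $B_r\subset M$ has gradient bounded on $B_{r/2}$ in terms of $g$, $r$ and $\operatorname{osc}u$. By elliptic regularity, a gradient bound gives interior bounds on all higher derivatives.

The first lemma is a variant of [AB2, Theorem 4.2].

**Lemma 2.1.** *Suppose $Y$ calibrates $E$, $x\in\partial E$, and the mean oscillation of $Y$ on $B_r(x)$ tends to $0$ with $r$. Then $x$ is regular, and the averages of $Y$ on $B_r(x)$ tend to $\nu(x)$.*

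*Proof.* Rescale about $x$ along any sequence $r\to0$. Along a subsequence, the fields converge in $L^1(B_1)$ to a constant $v$ with $|v|\le1$, and the sets converge to a cone $E_\infty$. By (F1), $v\cdot D1_{E_\infty}=|D1_{E_\infty}|$ in $B_1$. So $E_\infty$ is the half-space with inner normal $v$. ∎

**Lemma 2.2.** *If $Y$ calibrates $E$ and $F$, and $x\in\partial E\cap\partial F$, then $E=F$ near $x$.*

*Proof.* We have
$$|D1_{E\cap F}|+|D1_{E\cup F}|\le|D1_E|+|D1_F|=\operatorname{div}(1_{E\cap F}Y)+\operatorname{div}(1_{E\cup F}Y).$$
So equality holds, $E\cap F$ and $E\cup F$ are calibrated, and $x$ lies in the boundary of one of them. That set is nested with both $E$ and $F$. Apply (F3). ∎

In §§3–5, constants depend only on $(M,g)$ unless indicated. Fix $r_0\in(0,1)$ so that balls of radius $4r_0$ are convex and nearly Euclidean. Balls in $M\times\mathbb R$ are written $\mathbf B_r$.

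## 3. The canonical calibration

Call a smooth closed $1$-form $\omega$ a *solution* if
$$\operatorname{div}X=0,\qquad\text{where } X=\frac{\omega^\sharp}{\sqrt{1+|\omega|^2}} .$$
Its local primitives solve the minimal surface equation. With $\theta=\theta_X$, we have $\omega^\sharp=X/\theta$.

**Lemma 3.1.** *Every $a\in H^1(M;\mathbb R)$ contains a unique solution $\omega_a$. It minimizes $\int\sqrt{1+|\eta|^2}$ over $\eta\in a$. The minimum $\Phi(a)$ satisfies $\|a\|\le\Phi(a)\le\|a\|+\operatorname{vol}M$. Moreover $\omega_a=\eta_a+df$, with $\eta_a$ harmonic and $\|f\|_\infty\le C(1+\|a\|)$.*

*Proof.* By strict convexity, a solution is the unique minimizer in its class. The bounds on $\Phi$ follow from $|\eta|\le\sqrt{1+|\eta|^2}\le1+|\eta|$.

Write $\omega_a=du$ on $B_{2r_0}(x)$. The graph of $u$ is minimal and has area at most $\Phi(a)$. By monotonicity, it has area at least $c$ in any ball of radius $r_0$ centered at one of its points over $B_{r_0}(x)$. There are at least $\operatorname{osc}_{B_{r_0}(x)}u/(2r_0)$ disjoint such balls. So this oscillation is at most $C(1+\|a\|)$, which gives the bound on $f$, normalized to have mean zero.

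By this bound and (F4), the set of classes containing a solution is closed. It is open by the implicit function theorem. Indeed, the linearization in $f$ has the form $\operatorname{div}(Q\nabla\,\cdot)$ with $Q$ positive definite, and is invertible between Hölder spaces of mean-zero functions. The set contains $0$, so it is everything. ∎

**Lemma 3.2.** *For each $\rho\in B^*$, the maximizer $X_\rho$ exists and is unique. If $\|\rho\|_*<1$, then $X=X_\rho$ comes from a solution, and*
$$\int_M\frac{1-X\cdot Y}{\theta}=\mathcal A(X)\le\operatorname{vol}M\qquad\text{for all }Y\in\mathcal C_\rho. \tag{3.1}$$
*If $\|\rho\|_*=1$, then $\hat X_{s\rho}\to\hat X_\rho$ in $L^2$ as $s\uparrow1$.*

*Proof.* Uniqueness follows from strict concavity.

If $\|\rho\|_*<1$, the convex function $\Phi(a)-\langle\rho,a\rangle$ is coercive, so it has a minimum point $a$. Then $\omega_a$ minimizes $\int\sqrt{1+|\eta|^2}-\langle\rho,[\eta]\rangle$ among all smooth closed forms. The first variation shows that its field $X$ has class $\rho$.

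For $Y\in\mathcal C_\rho$ we have $\int\omega_a(Y)=\int\omega_a(X)$, which is (3.1). Since $\frac12|\hat X-\hat Y|^2=1-X\cdot Y-\theta\theta_Y$, it follows that
$$\int_M\frac{|\hat X-\hat Y|^2}{2\theta}=\mathcal A(X)-\mathcal A(Y). \tag{3.2}$$
So $X$ is the maximizer.

Now let $\|\rho\|_*=1$. Any weak limit $X$ of $X_{s\rho}$ as $s\uparrow1$ lies in $\mathcal C_\rho$. By concavity, $\mathcal A$ is weakly upper semicontinuous. Also $\mathcal A(X_{s\rho})\ge\mathcal A(sY)\ge\mathcal A(Y)$ for all $Y\in\mathcal C_\rho$. Hence $X$ is the maximizer $X_\rho$, and $\mathcal A(X_{s\rho})\to\mathcal A(X_\rho)$. Applying (3.2) to $X_{s\rho}$ and $sX_\rho$, and using $\theta\le1$, gives the strong convergence. ∎

## 4. Uniform estimates

Let $\omega$ be any solution. For $x\in M$, let $u_x$ be its primitive on $B_{4r_0}(x)$ with $u_x(x)=0$. Put
$$E_x=\{(y,t):t<u_x(y)\},\qquad \Sigma_x=\partial E_x.$$
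The unit field $N=\hat X$ on $M\times\mathbb R$ is divergence-free and is the inner normal of $E_x$. So $E_x$ is minimizing. For nearby $x,y$, the sets $E_x,E_y$ are vertical translates on their common domain, and hence are nested.

With $\mathrm{II}$ the second fundamental form, define
$$r(x)=\sup\{r\le r_0:\ |\mathrm{II}|\le1/r\text{ on }\Sigma_x\cap\mathbf B_r(x,0)\}.$$

**Lemma 4.1.** $|\nabla\hat X|(x)\le C/r(x)$.

*Proof.* On $\Sigma=\Sigma_x$, write $\partial_t=T-\theta N$ with $T$ tangent. Since $N$ is independent of $t$, we have $\nabla_TN=\theta\nabla_NN$. Differentiating $\theta=-N\cdot\partial_t$ and using the symmetry of $\mathrm{II}$ gives $\nabla^\Sigma\theta=-\nabla_TN$. Therefore
$$|\nabla N|^2=|\mathrm{II}|^2+|\nabla^\Sigma\log\theta|^2 .$$
As $\partial_t$ is a Killing field, the positive function $\theta$ solves the Jacobi equation
$$\Delta_\Sigma\theta+\big(|\mathrm{II}|^2+\operatorname{Ric}(N,N)\big)\theta=0. \tag{4.1}$$
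After rescaling by $1/r(x)$, a neighborhood of definite size of $(x,0)$ in $\Sigma$ is a graph over its tangent plane with bounded $C^2$ norm. The potential in (4.1) is bounded there. Harnack's inequality and the interior $C^1$ estimate give $|\nabla^\Sigma\theta|\le C\theta/r(x)$ at $(x,0)$. ∎

**Lemma 4.2.** *Let $E,E'\subset\mathbb R^m$ be nested minimizing cones with vertices $0$ and $v$. If $E$ is not a half-space, it is invariant under translation by $\mathbb Rv$.*

*Proof.* Taking complements if needed, assume $E\subset E'$. Blowing down gives $E\subset E'-v$. Both are cones with vertex $0$, so they are equal by (F3). Thus $E\subset E+v$, and by scaling $E\subset E+tv$ for all $t>0$.

It follows that $f=-\nu\cdot v$ is a nonnegative Jacobi field, homogeneous of degree zero. On the regular part of the link of the cone, it satisfies $\Delta f+|\mathrm{II}|^2f=0$. Testing with $\zeta^2/(1+f)$ gives
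$$\int\zeta^2|\mathrm{II}|^2\frac f{1+f}\le\int|\nabla\zeta|^2 .$$
By (F2) and the area bounds, there are cutoffs $\zeta\to1$, supported in the regular part, with $\int|\nabla\zeta|^2\to0$. So $|\mathrm{II}|^2f\equiv0$.

The regular part of $\partial E$ is connected by (F3). By the strong maximum principle, either $f\equiv0$ or $f>0$. In the second case $\mathrm{II}\equiv0$ and $E$ is a half-space. So $f\equiv0$, which means $v\cdot D1_E=0$. ∎

By (F1), for a suitable $C_0$ the quantity
$$\Theta(x,s)=e^{C_0s}s^{-n}\mathcal H^n\big(\Sigma_x\cap\mathbf B_s(x,0)\big),\qquad 0<s\le r_0,$$
is nondecreasing in $s$ and bounded independently of $\omega$.

**Lemma 4.3.** *For each $\gamma\in(0,\frac12)$ there is $\delta\in(0,r_0)$ with the following property. For any solution and any $0<s\le\delta^2$, let*
$$S=\{x:\ r(x)<\delta s,\ \ \Theta(x,s/\delta)-\Theta(x,\delta s)<\delta\}.$$
*If $n\le7$, then $S=\emptyset$. If $n\ge8$, the part of $S$ in any ball of radius $s$ is covered by $c_n\gamma^{8-n}$ balls of radius $\gamma s$, where $c_n\geq 1$ depends only on $n$.*

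*Proof.* Otherwise take counterexamples with $\delta_j\to0$ and scales $s_j$. Let $S_j$ be the nonempty part of $S$ in a ball of radius $s_j$ where the assertion fails. Choose $x_j\in S_j$ and rescale by $1/s_j$ about $(x_j,0)$. Along a subsequence, $E_{x_j}$ converges to a minimizing set $E\subset\mathbb R^{n+1}$, and $\overline{S_j}$ converges to a compact set $S_\infty\subset\overline B_2\subset\mathbb R^n\times\{0\}$.

The pinching of $\Theta$ makes $E$ a cone with vertex $0$. It is not a half-space, since smooth convergence would then give $r(x_j)\ge s_j$. Let $V$ be the largest linear subspace under which $E$ is invariant. The cone $E$ is nested with its vertical translates, so $\partial_t\in V$ by Lemma 4.2. By (F2),
$$1\le\dim V\le n-7 .$$
This is a contradiction if $n\le7$.

Let $n\ge8$. Any $v\in S_\infty$ is a limit of points $y_j\in S_j$. The sets $E_{y_j}$ subconverge to a minimizing cone with vertex $v$ that is nested with $E$. By Lemma 4.2, $v\in V$. So $S_\infty$ lies in $V\cap(\mathbb R^n\times\{0\})$, which has dimension at most $n-8$. It is therefore covered by $c_n\gamma^{8-n}$ balls of radius $\gamma/2$. For large $j$, this contradicts the choice of $S_j$. ∎

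**Proposition 4.4.** *The following hold uniformly over all solutions. If $n\le7$, then $r\ge c>0$. If $n\ge8$, $\beta>0$ and $0<\varepsilon<1$, then $\{r<\varepsilon\}$ is covered by $C_\beta\varepsilon^{8-n-\beta}$ balls of radius $\varepsilon$.*

*Proof.* Take $\gamma,\delta$ as in Lemma 4.3 and put $s_i=\gamma^i\delta^2$. Call $i\geq0$ *bad* for $x$ if $\Theta(x,s_i/\delta)-\Theta(x,\delta s_i)\ge\delta$. The intervals $[\delta s_i,s_i/\delta]$ have overlap bounded in terms of $\gamma$ and $\delta$. So each $x$ has at most $Q=Q(\gamma,\delta)$ bad indices.

If $n\le7$, some $i\le Q$ is not bad, and Lemma 4.3 gives $r(x)\ge\delta s_Q$.

If $n\ge8$, partition $\{r<\delta s_k\}$ according to the set of bad indices less than $k$. There are at most $(k+1)^Q$ parts. Cover each part successively by balls of radii $s_0,\dots,s_k$. Passing from $s_i$ to $s_{i+1}$ multiplies the number of balls by at most $C\gamma^{-n}$ if $i$ is bad, and by at most $c_n\gamma^{8-n}$ otherwise. Thus
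$$C_\gamma(k+1)^Q(c_n\gamma^{8-n})^k$$
balls of radius $s_k$ suffice. Choose $\gamma$ with $c_n\le\gamma^{-\beta/2}$, and then $k$ with $\delta s_k\geq\varepsilon$ comparable to $\varepsilon$. ∎

## 5. Proof of Theorem A

Lemma 4.1 and Proposition 4.4 bound $|\nabla\hat X|$ uniformly if $n\le7$. In general they give
$$\operatorname{vol}\{|\nabla\hat X|>C/\varepsilon\}\le C_\beta\varepsilon^{8-\beta}.$$
Together with Lemma 3.2, this proves part (1).

If $\|\rho\|_*<1$, then $X_\rho$ is smooth with $|X_\rho|<1$, and Lemma 2.1 gives $\Lambda_\rho=\emptyset$. It remains to treat $\|\rho\|_*=1$. We first show that graphs can degenerate only by becoming vertical.

**Lemma 5.1.** *Let $\omega_j$ be solutions and let $x_j\to x$. Suppose the corresponding sets $E_{x_j}$ converge to $E$ in $B_{3r_0}(x)\times\mathbb R$. Then one of the following holds.*

* *(a) The forms $\omega_j$ are uniformly bounded near $x$.*
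* *(b) Near $p=(x,0)$ we have $E=E'\times\mathbb R$, with $x\in\partial E'$.*

*Proof.* By (F1), $p\in\partial E$. The function $\vartheta=-\nu\cdot\partial_t$ is a nonnegative Jacobi field on the regular part of $\partial E$. By (F3), there is a ball $\mathbf B_{3R}(p)$ in which either $\vartheta\equiv0$, or $\vartheta>0$ at every regular point. In the first case $\partial_t1_E=0$, which gives (b).

In the second case, fix $\tau>0$ and put $v_j=(1-\theta_j/\tau)_+$ on the smooth hypersurface $\Sigma_j=\partial E_{x_j}$. By (4.1), $\Delta v_j\ge-C$ weakly, with $C$ independent of $\tau$. The mean value inequality on minimal submanifolds and the area bounds give
$$\sup_{\Sigma_j\cap\mathbf B_R(p)}v_j\le CR^{-n}\mathcal H^n\big(\Sigma_j\cap\mathbf B_{2R}(p)\cap\{\theta_j<\tau\}\big)+CR^2 .$$
Shrink $R$ so that $CR^2<\frac14$. By (F1), the upper limit of the measure on the right is at most $\mathcal H^n(\{\vartheta\le\tau\}\cap\overline{\mathbf B}_{2R}(p))$, which tends to $0$ with $\tau$.

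So for a small fixed $\tau$ and all large $j$, we have $\theta_j\ge\tau/2$ on $\Sigma_j\cap\mathbf B_R(p)$. Integrating along geodesics from $x_j$, we see that the graph stays in $\mathbf B_R(p)$ over $B_{\tau R/8}(x_j)$. Hence $|\omega_j|\le2/\tau$ there, which is (a). ∎

Take $s_j\uparrow1$. Let $X_j=X_{s_j\rho}$, with associated $\omega_j,\theta_j,r_j$. Write $X=X_\rho$ and $\theta=\theta_X$. Pass to a subsequence so that, for each $k$, the closures of $\{r_j<1/k\}$ converge in the Hausdorff sense to a possibly empty compact set $Z_k$. Put $Z=\bigcap_kZ_k$.

By Proposition 4.4, $Z$ is empty for $n\le7$ and has upper Minkowski dimension at most $n-8$ otherwise. Near each point outside $Z$, the functions $r_j$ are eventually bounded below. So $\hat X_j\to\hat X$ locally uniformly on $M\setminus Z$, and $\hat X$ is locally Lipschitz there.

The set
$$\Lambda=Z\cup\{x\notin Z:\theta(x)=0\}$$
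is closed. Off $\Lambda$ the forms $\omega_j$ are locally bounded, so $X$ is smooth by (F4). Also $\Lambda\ne\emptyset$, since otherwise $\|\rho\|_*\le\max|X|<1$. Lemma 2.1, applied to $X$, gives $\Lambda_\rho\subset\Lambda$ and $Z_\rho\subset Z$.

**The reverse inclusions.** Let $x\in\Lambda$. If $x\in Z$, choose $x_j\to x$ with $r_j(x_j)\to0$ along a subsequence. Otherwise put $x_j=x$, so that $\theta_j(x_j)\to0$. Pass to a subsequence along which $E_{x_j}$ converges. In either case (F4) excludes alternative (a) of Lemma 5.1, so we obtain $E'$ with $x\in\partial E'$. If $x\in Z$, then $x$ is a singular point of $\partial E'$, since smooth convergence would otherwise bound $r_j(x_j)$ below.

We must show that every $Y\in\mathcal C_\rho$ calibrates $E'$. The measure
$$\mu=|D1_{E'}|-\operatorname{div}(1_{E'}Y)$$
satisfies $0\le\mu\le2|D1_{E'}|$. Both $Z$ and the singular set of $\partial E'$ are $\mathcal H^{n-1}$-null. So it suffices to show that $\mu=0$ near each regular point $y\in\partial E'\setminus Z$.

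Let $d$ be the signed distance to $\partial E'$ on a small neighborhood $U$ of $y$, positive in $E'$. The graphs converge smoothly near $(y,0)$, and $\hat X_j$ converges uniformly on $U$. So $\hat X=(\nu,0)$ on $\partial E'\cap U$. As $\hat X$ is Lipschitz, there is a constant $C_U$ with
$$|X-\nabla d|+\theta\le C_U|d|\quad\text{on }U. \tag{5.1}$$
By (3.1), for every $\varepsilon>0$,
$$\int_M\frac{1-s_jX_j\cdot Y}{\theta_j+\varepsilon}\le\operatorname{vol}M.$$
Let $j\to\infty$, use (5.1), and let $\varepsilon\to0$. This gives $\int_U(1-X\cdot Y)/|d|<\infty$. By (5.1) again,
$$\int_U\frac{1-Y\cdot\nabla d}{|d|}<\infty . \tag{5.2}$$
Approximate $1_{E'}$ by $\min(1,d_+/\varepsilon)$. For $0\le\varphi\in C_c^\infty(U)$, (5.2) gives
$$\mu(\varphi)=\lim_{\varepsilon\to0}\frac1\varepsilon\int_{\{0<d<\varepsilon\}}\varphi\,(1-Y\cdot\nabla d)=0 .$$
Thus $\partial E'$ is a $\rho$-sheet, and so $\Lambda=\Lambda_\rho$ and $Z=Z_\rho$. The discontinuity assertion in part (2) follows from Lemma 2.1.

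**Flow boxes.** By Lemma 2.2, the sheets join into disjoint leaves. By Lemma 2.1, their unit normal off $Z$ is $X$. Near a point of $\Lambda\setminus Z$, choose coordinates $(y,z)\in\mathbb R^{n-1}\times\mathbb R$ in which $X^\perp$ is given by $dz=P(y,z)\cdot dy$, with $P$ Lipschitz. Let $h(y,z)=\zeta(1)$, where
$$\zeta'(t)=P(ty,\zeta(t))\cdot y,\qquad\zeta(0)=z .$$
By Gronwall's inequality, $(y,z)\mapsto(y,h(y,z))$ is a bi-Lipschitz chart near the origin.

A smooth sheet tangent to $X^\perp$ passes through each point of the closed set $\Lambda$ in this chart. By uniqueness for ODEs, a trajectory that meets $\Lambda$ stays in one leaf. So $\Lambda$ corresponds to the product of a disc and a closed set, and the horizontal discs parametrize pieces of leaves. This is a Lipschitz flow box, and Theorem A is proved. ∎

## 6. Proof of Theorem B

Integral cycles in $a$ are the currents $Du$, where $u$ is an integer-valued $a$-equivariant $BV_{\rm loc}$ function on the universal cover. Their least mass is $\|a\|$ [Fe]. Call the cycles attaining it *minimizers*.

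If $\rho\in B^*$ and $\langle\rho,a\rangle=\|a\|$, then every $Y\in\mathcal C_\rho$ calibrates all the superlevel sets of a minimizer, by the coarea formula. So the support of a minimizer is a locally finite union of $\rho$-sheets. Lemmas 2.1 and 2.2 now give (2)⇒(1). The implication (3)⇒(2) is trivial.

We also note that

$$\text{every minimizer in }ka\text{ is a sum of }k\text{ minimizers in }a. \tag{6.1}$$

Indeed, $u=\sum_{i=0}^{k-1}\lfloor(u+i)/k\rfloor$. Each summand is $a$-equivariant, and the masses add by the coarea formula.

Assume (1), and fix $\rho$ as above. Let $K$ be the union of the supports of the minimizers in $a$. In this section, a *leaf* is a cooriented component of one of these supports. We need three observations.

* Distinct leaves are disjoint, by Lemma 2.2. A leaf $L$ has area $\langle\rho,[L]\rangle$.
* A connected hypersurface $L'$ homologous to a leaf $L$ has at least the area of $L$, and is a leaf if equality holds. To see this, replace one copy of $L$ by $L'$ in a minimizer.
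* The set $K$ is compact. If leaves $L_j$ contain points converging to a point of a leaf $L$, then they are eventually normal graphs converging smoothly to $L$.

For the third observation, use compactness of minimizers and apply (F1) to their superlevel sets. This shows that $L_j$ eventually covers $L$ under normal projection. The covering has one sheet, since $L_j$ is connected and embedded and $L$ is two-sided.

### Step 1. A smooth calibration near $K$

We construct a smooth divergence-free field $X_0$ on a neighborhood $O$ of $K$ such that
$$X_0=\nu\ \text{ on }K,\qquad |X_0|<1\ \text{ on }O\setminus K. \tag{6.2}$$
For a leaf $L$, let $J=-\Delta-|\mathrm{II}|^2-\operatorname{Ric}(\nu,\nu)$. Its first eigenvalue is $\lambda\ge0$, with eigenfunction $\phi>0$.

*Case $\lambda>0$.* The normal graphs of $t\phi$ foliate a neighborhood of $L$. Their mean curvature $H=\operatorname{div}\nu=\lambda t\phi+O(t^2)$ has the sign of $t$. Solve $\partial_\nu q+Hq=0$ with $q=1$ on $L$. Then $X_0=q\nu$ is divergence-free, and $0<q<1$ off $L$. In particular, nearby graphs have larger area, so $L$ is isolated in $K$.

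*Case $\lambda=0$.* Call such a leaf *degenerate*. The linear map $(v,h)\mapsto(Jv-h,\int_L\phi v)$ is an isomorphism $C^{2,\alpha}\times\mathbb R\to C^{0,\alpha}\times\mathbb R$. By the implicit function theorem, as in [BBN], the graphs of constant mean curvature close to $L$ form a smooth foliation $L_t$, with $L_0=L$ and initial speed a positive multiple of $\phi$. It includes every leaf close to $L$.

Let $h(t)$ be the mean curvature and $m(t)$ the area of $L_t$. Let $w>0$ be the normal speed and $\bar w(t)$ its mean over $L_t$. Then $m'=h\bar wm$. Solve $\Delta_{L_t}\psi=\bar w-w$ with $\psi$ of mean zero, and put
$$X_0=q\Big(\nu+\frac hw\nabla^{L_t}\psi\Big),\qquad q=\frac{m(0)}{m(t)} . \tag{6.3}$$
We have $\operatorname{div}(q\nu)=qh(w-\bar w)/w$. A field $V$ tangent to the foliation satisfies $\operatorname{div}V=w^{-1}\operatorname{div}_{L_t}(wV)$. Hence $\operatorname{div}X_0=0$.

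The function $e=m-m(0)$ is nonnegative, vanishes exactly when $L_t$ is a leaf, and satisfies $e'(0)=e''(0)=0$. Given $\varepsilon>0$, choose $t_0$ so that $|e''|\le\varepsilon$ on $[-2t_0,2t_0]$. For $|t|\le t_0$, Taylor's formula gives
$$0\le e\big(t-e'(t)/\varepsilon\big)\le e(t)-\frac{e'(t)^2}{2\varepsilon}.$$
Since $|h|\le C|e'|$, we obtain
$$|X_0|^2\le\frac{1+C\varepsilon e}{(1+e/m(0))^2},$$
with $C$ independent of $\varepsilon$. For small $\varepsilon$, this proves (6.2) near $L$.

*Patching.* Formula (6.3) is unchanged by increasing reparametrizations of $t$. The foliation is locally unique, and nearby leaves have equal area. So the field built from a degenerate leaf $L$ agrees, near any sufficiently close degenerate leaf $L'$, with the field built from $L'$. These compatible germs define one field on a neighborhood of the compact union of the degenerate leaves.

Only finitely many leaves are not contained in this neighborhood, since leaves can accumulate only on degenerate ones. Those finitely many are isolated in $K$. Remove small closed neighborhoods of them from the domain, and use the first construction there. This gives (6.2).

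### Step 2. Extension across the complement

By compactness of $M\setminus O$, only finitely many components of $M\setminus K$ are not contained in $O$. Let $G$ be one of them.

If leaves accumulate on one side of a leaf $L$, then the region between $L$ and a nearby leaf lies in $O$ and is disjoint from $G$. If they do not, a collar on that side misses $K$. Hence the metric completion $\bar G$ is a compact connected manifold whose boundary consists of finitely many copies of leaves. Write $\partial_\pm$ for the parts of the boundary where $\nu=\pm\mathbf n$, with $\mathbf n$ the outer normal. Then
$$\int_{\partial\bar G}X_0\cdot\mathbf n=|\partial_+|-|\partial_-|=\langle\rho,[\partial G]\rangle=0 .$$

Let $G_\varepsilon$ be the set of points at distance greater than $\varepsilon$ from $\partial\bar G$. Fix a small $\varepsilon_0$. Put $\xi=\chi X_0$, where $0\le\chi\le1$ is a cutoff supported in a collar and equal to $1$ outside $G_{\varepsilon_0}$. Then $|\xi|<1$ in $G$. The function $\operatorname{div}\xi$ is supported in $\overline{G_{\varepsilon_0}}$ and has integral zero. For $\varepsilon<\varepsilon_0$, set
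$$\kappa_\varepsilon=\tfrac12\Big(1+\max_{\overline{G_\varepsilon}}|\xi|\Big)<1,\qquad \ell_\varepsilon(f)=\int_{\partial G_\varepsilon}f\,X_0\cdot\mathbf n .$$
Note that $\kappa_\varepsilon\to1$ as $\varepsilon\to0$.

**Claim.** *For small $\varepsilon$, every set $E\subset G_\varepsilon$ of finite perimeter satisfies $\ell_\varepsilon(1_E)\le\kappa_\varepsilon|D1_E|(G_\varepsilon)$.*

Suppose sets $E_\varepsilon$ violate this along a sequence $\varepsilon\to0$. Their perimeters are bounded, so a subsequence converges in $L^1$ to a set $E\subset G$ of finite perimeter. By the divergence theorem,
$$\int_{G_\varepsilon}\big(\kappa_\varepsilon|D1_{E_\varepsilon}|-\xi\cdot D1_{E_\varepsilon}\big)<\int_{E_\varepsilon}\operatorname{div}\xi . \tag{6.4}$$
The measure on the left is nonnegative. Lower semicontinuity, applied with compactly supported cutoffs, gives $\int_G(|D1_E|-\xi\cdot D1_E)\le\int_E\operatorname{div}\xi$. Equivalently,
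$$|D1_E|(G)\le e_+-e_-,$$
where $e_\pm$ is the area of the trace of $E$ on $\partial_\pm$.

Let $T$ be a sum of $k$ minimizers whose supports together contain all boundary leaves of $G$. Regard $E$ as a subset of $M$. The cycle $T+D1_E$ has class $ka$ and mass
$$k\|a\|+|D1_E|(G)-e_++e_-\le k\|a\| .$$
By (6.1) it is supported in $K$. So $|D1_E|(G)=0$, and $E$ is empty or all of $G$. Therefore
$$v_\varepsilon=\min\big(\operatorname{vol}(G_{\varepsilon_0}\cap E_\varepsilon),\ \operatorname{vol}(G_{\varepsilon_0}\setminus E_\varepsilon)\big)\to0 .$$
The right side of (6.4) is at most $Cv_\varepsilon$. On the connected domain $G_{\varepsilon_0}$ we have $\kappa_\varepsilon-|\xi|\ge c>0$. By the relative isoperimetric inequality, the left side of (6.4) is at least $c\,v_\varepsilon^{(n-1)/n}$. The strict inequality $c\,v_\varepsilon^{(n-1)/n}<Cv_\varepsilon$ is impossible for small $v_\varepsilon\geq0$. This proves the claim.

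Fix such an $\varepsilon$. Since $\ell_\varepsilon(1)=0$, the coarea formula gives $|\ell_\varepsilon(f)|\le\kappa_\varepsilon\int_{G_\varepsilon}|df|$ for all $f\in C^\infty(\overline{G_\varepsilon})$. By Hahn–Banach, there is a field $Y$ on $G_\varepsilon$ with
$$|Y|\le\kappa_\varepsilon,\qquad\int_{G_\varepsilon}df(Y)=\ell_\varepsilon(f).$$
Extend $Y$ by $X_0$ on $G\setminus G_\varepsilon$. The result is weakly divergence-free, and its length is bounded away from $1$ on $G_{\varepsilon/4}$.

Finally we apply de Rham's regularization. Choose vector fields $V_1,\dots,V_l$ compactly supported in $G_{\varepsilon/4}$ and spanning $TM$ over $\overline{G_{\varepsilon/2}}$. Average the pullbacks of $\iota_Y\mathrm{vol}$ by the time-one flows of $\sum h_iV_i$, against a smooth probability density concentrated near $h=0$.

The averaged form is closed, has length less than $1$ on $G$, and is unchanged outside $G_{\varepsilon/4}$. It is smooth near $\overline{G_{\varepsilon/2}}$ because the $V_i$ span there. It is smooth elsewhere because only values of $X_0$ enter the average.

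Doing this in each of the finitely many components $G$ gives a smooth calibration on $M$. It equals $\nu$ on $K$ and has length less than $1$ off $K$. This proves (3). ∎

## 7. The stable norm

### Proof of Theorem C

Put $U=M\setminus\Lambda_\rho$. The direction space of the smallest face containing $\rho$ is
$$V_\rho=\{\sigma:\ \rho\pm\varepsilon\sigma\in B^*\text{ for some }\varepsilon>0\}.$$

By Poincaré duality on $U$, a class in the image of $H_1(U;\mathbb R)$ is represented by a smooth divergence-free field $W$ with compact support in $U$. By Theorem A(3), $|X_\rho\pm\varepsilon W|\le1$ for small $\varepsilon$. So this class lies in $V_\rho$.

Conversely, suppose $\rho\pm\sigma\in B^*$. Put
$$X_\pm=X_{\rho\pm\sigma},\qquad W=\tfrac12(X_+-X_-),\qquad Z'=Z_{\rho+\sigma}\cup Z_{\rho-\sigma}.$$
These fields are locally Lipschitz off $Z'$. Since $\frac12(X_++X_-)\in\mathcal C_\rho$, Lemma 2.1 shows that it has length $1$ on $\Lambda_\rho\setminus Z'$. Hence $W=0$ there.

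Let $\eta$ be a smooth closed $1$-form on $M$ with $\eta=df$ on $U$. Put $f_k=k\arctan(f/k)$. The bounded field $f_kW$, extended by zero on $\Lambda_\rho$, is locally Lipschitz on $M\setminus Z'$. Its divergence is $1_U\,df_k(W)$ almost everywhere. As $Z'$ is compact and $\mathcal H^{n-1}$-null, the divergence theorem gives $\int_Udf_k(W)=0$. Letting $k\to\infty$,
$$\langle\sigma,[\eta]\rangle=\int_U\eta(W)=0 .$$
So $\sigma$ annihilates the kernel of $H^1(M;\mathbb R)\to H^1(U;\mathbb R)$. This means that $\sigma$ lies in the image of $H_1(U;\mathbb R)$. That image is spanned by classes of loops, so it is rational.

Finally, the subdifferential at $a$ is the face $\{\rho\in B^*:\langle\rho,a\rangle=\|a\|\}$. The function $\|a+tb\|$ is differentiable at $0$ exactly when $b$ is constant on this face. For $\rho$ in its relative interior, this says that $b$ annihilates $V_\rho$. ∎

### Proof of Theorem D

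It suffices to show that
$$|a\smile b|\log(1/\tau)\le C\qquad\text{whenever }0<\tau<1\text{ and }2-\|a+b\|\le\tau^2. \tag{7.1}$$
Choose $\rho\in B^*$ with $\langle\rho,a+b\rangle=\|a+b\|$, and let $X=X_{(1-\tau^2)\rho}$. This field is smooth, and $|\nabla X|\le C$ by Theorem A. Its class pairs with each of $a$ and $b$ to give at least $1-2\tau^2$. Its flow $\phi_t$ preserves volume, and for $|t|\le1$,
$$|D\phi_t|\le C,\qquad|\phi_t^*X^\flat-X^\flat|\le C|t|. \tag{7.2}$$

By Lemma 3.1, the form $\tau^2\omega_{a/\tau^2}=\eta_a+df$ has $L^1$ norm at most $1+C\tau^2$, and $\|f\|_\infty\le C$. Apply the Hodge heat flow for time $\tau^2$, obtaining $\alpha=\eta_a+d(e^{\tau^2\Delta}f)\in a$. By the Bochner formula, the flow increases $L^1$ norms by a factor of at most $e^{C\tau^2}$. Together with the maximum principle and the gradient estimate for the heat equation, this gives
$$\|\alpha\|_{L^1}\le1+C\tau^2,\qquad\|\alpha\|_{L^\infty}\le C/\tau,\qquad\Big|\int_\gamma\alpha\Big|\le C$$
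for all paths $\gamma$ of length at most $2$.

Put $D_\alpha=|\alpha|-\alpha(X)\ge0$ and $e_\alpha=\big|\alpha-|\alpha|X^\flat\big|$. Then $\int D_\alpha\le C\tau^2$ and $e_\alpha^2\le2|\alpha|D_\alpha$. So
$$\|e_\alpha\|_{L^1}\le C\tau,\qquad\|e_\alpha\|_{L^\infty}\le C/\tau .$$
The integral of $\alpha(X)$ along an orbit for $|t|\le1$ is bounded by $C$. Writing $|\alpha|=\alpha(X)+D_\alpha$, we therefore get, for every bounded $F\ge0$,
$$\int_{-1}^1\!\int_MF\,(|\alpha|\circ\phi_t)\,dt\le C\|F\|_{L^1}+C\tau^2\|F\|_{L^\infty}. \tag{7.3}$$
Construct $\beta\in b$ in the same way.

For each $t$, the form $\alpha\wedge\phi_t^*\beta$ represents $a\smile b$. Since $X^\flat\wedge X^\flat=0$, (7.2) gives, for $0<t\le1$,
$$|a\smile b|\le C\int_M\Big(t\,|\alpha|\,(|\beta|\circ\phi_t)+e_\alpha\,(|\beta|\circ\phi_t)+e_\beta\,(|\alpha|\circ\phi_{-t})\Big).$$
Integrate against $dt/t$ over $[\tau,1]$ and apply (7.3) and its analogue for $\beta$. The first term contributes at most $C(1+\tau)$. Each of the other two contributes at most $\tau^{-1}\cdot C\tau$. This proves (7.1). ∎

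## 8. Sharpness

**Lipschitz cannot be improved to $C^1$.** On $(\mathbb R/2\pi\mathbb Z)^n$, with coordinates $x,y$ and $z=(z_1,\dots,z_{n-2})$, take the real-analytic metric
$$g=dx^2+f(x)^2dy^2+|dz|^2,\qquad f=\big(1-\tfrac14\sin^2x\big)^{-1/2}.$$
For $0<\kappa\le1$, the field
$$Y_\kappa=\kappa f^{-1}\partial_x+f^{-1}\sqrt{1-\kappa^2f^{-2}}\;\partial_y$$
is divergence-free and has unit length. The field $Y_1$ calibrates $\{x=0\}$. It is not $C^1$, since $\sqrt{1-f^{-2}}=\frac12|\sin x|$.

We show that $Y_1$ is the only calibration in its class. Let $Y$ be another, and let $\bar Y$ be its average under translations in $(y,z)$. Then $f\bar Y^x$ is constant, and pairing with $dx$ shows that it equals $1$. The bound $|\bar Y|\le1$ gives $f\bar Y^y\le\sqrt{1-f^{-2}}$, and pairing with $dy$ forces equality. So $\bar Y=Y_1$. Since unit vectors are extreme points of the unit ball, $Y=Y_1$.

**The rate in Theorem D is optimal.** In the same example, for $\kappa<1$ the closed form
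$$\eta_\kappa=dy+\frac{\kappa\,dx}{f\sqrt{f^2-\kappa^2}}$$
is pointwise a positive multiple of $Y_\kappa^\flat$. Its class is $[dy]+T_\kappa[dx]$, with $T_\kappa\asymp\log\frac1{1-\kappa}$ as $\kappa\to1$.

Let $a$ and $b_\kappa$ be the unit classes in the directions of $[dx]$ and $[\eta_\kappa]$. Then $\langle[Y_\kappa],a\rangle=\kappa$, $\langle[Y_\kappa],b_\kappa\rangle=1$, and $|a\smile b_\kappa|\asymp1/T_\kappa$. Hence
$$2-\|a+b_\kappa\|\le1-\kappa\le\exp\big(-c/|a\smile b_\kappa|\big).$$

**The exponent $8$ and the dimension $n-8$ are optimal.** There are closed oriented $8$-manifolds containing a singular homologically minimizing hypersurface [Sm]; see also [Li]. Let $\rho$ be a class that calibrates it. By the Poincaré inequality, a $W^{1,8}$ field in dimension $8$ has vanishing mean oscillation at every point. So Lemma 2.1 shows that $\mathcal C_\rho$ contains no $W^{1,8}$ field.

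For $n>8$, take the product with a flat torus $T^{n-8}$ and the class of $(X_\rho,0)$. It calibrates the product hypersurface, whose singular set has dimension $n-8$. A $W^{1,8}$ calibration in this class, averaged over the torus and projected to the first factor, would give one in $\mathcal C_\rho$. So none exists.
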